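\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\EE{\mathbb{E}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\fa{\mathfrak{a}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\title{Entropy rigidity for random walks in affine buildings\\ and symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterise equality in Ledrappier's entropy inequality for finitely supported random walks on discrete subgroups of real and $p$-adic semisimple groups of any rank $r\geq2$. Equality holds exactly when the harmonic measure has, up to logarithmic factors, a density in $L^{(r+1)/(r-1)}$. The exponent is optimal for $r\geq4$, and in no rank $r\geq 2$ does equality force absolute continuity. As an application, the singularity conjecture holds for all but finitely many Cayley graphs of each degree of a cocompact lattice in a real group of higher rank.
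\end{abstract}

\section*{Introduction}

Let $G$ be a real or $p$-adic semisimple group of rank $r$, acting on its symmetric space or affine building, and let $X_n=g_1\cdots g_n$ be a random walk on a discrete subgroup $\Gamma$, with finitely supported step distribution $\mu$. By the Multiplicative Ergodic Theorem the sequence $X_no$ is regular, in the sense of Kaimanovich \cite{K} for symmetric spaces and of Parkinson and Woess \cite{PW} for buildings. Thus it has a vector rate of escape $\lambda$. If the walk is non-elementary then it converges to a point of the space $\Omega$ of chambers at infinity. The law $\nu$ of this point is the \textit{harmonic measure}, and a basic problem is to compare $\nu$ with the Lebesgue measure $m$ on $\Omega$.

The first obstruction is Ledrappier's inequality \cite{L}
\[
h\leq2\rho(\lambda),
\]
where $h$ is the entropy of the walk and $2\rho$ is the sum of the positive roots. If the inequality is strict then $\nu$ is singular, and does not even have full dimension. In rank one the case of equality is rigid. For a symmetric non-degenerate walk on a cocompact lattice, Blach\`ere, Ha\"issinsky and Mathieu \cite[Theorem~1.5]{BHM} prove that equality holds if and only if $\nu$ has a \textit{bounded} density; see also Gou\"ezel, Math\'eus and Maucourant \cite{GMM}. These proofs rest on Ancona's inequality for the Green function. In higher rank that inequality fails even for isotropic walks.

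This paper gives the rigidity theorem in higher rank. Put
\[
q=\frac{r+1}{r-1},
\]
let $\kappa(g)$ be the vector distance from $o$ to $go$, and let $\nu_\delta$ be the density of $\nu$ at scale $\delta$. Theorem~\ref{thm:main} states that the following four conditions are equivalent:
\[
h=2\rho(\lambda),\qquad
\sup_n\sum_{\gamma\in\Gamma}\mu^n(\gamma)^q e^{(q-1)2\rho(\kappa(\gamma))}<\infty,\qquad
\|\nu_\delta\|_{L^q}=O\bigl(\log^2\tfrac1\delta\bigr),\qquad
\dim\nu=\dim\Omega.
\]
The first and last conditions concern only typical trajectories and typical points. The middle two constrain every element of $\Gamma$ and every point of $\Omega$. Putting $r=1$ formally gives $q=\infty$, the exponent of the rank one theorem. We do not assume that $\Gamma$ is a lattice or that $\mu$ is symmetric.

Two examples show that the differences from rank one are genuine. For each $r\geq4$ the theorem is false for every exponent larger than $q$ (Theorem~\ref{thm:sharp}). For each $r\geq2$ there is a walk with $h=2\rho(\lambda)$ whose harmonic measure is singular (Theorem~\ref{thm:web}), so the logarithmic factor cannot be replaced by a constant.

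The \textit{singularity conjecture} of Kaimanovich and Le Prince \cite{KL}, in its form for discrete subgroups of real groups, predicts that $\nu$ is always singular. It was recently proved for Fuchsian groups by B\'enard \cite{Be} and by Kosenko and Tiozzo \cite{KT}, and for cocompact Kleinian groups and some other hyperbolic lattices by Bogachev \cite{Bo}. In higher rank there are results for groups of infinite covolume, due to Kim and Zimmer \cite{KZ} and to Lee, Tiozzo and Van Limbeek \cite{LTV}, and the dimension of $\nu$ is studied by Ledrappier and Lessa \cite{LL}. We do not decide the conjecture for lattices of higher rank. We do obtain singularity criteria which can be checked on one group element or at one boundary point, and we deduce the conjecture for all but finitely many Cayley graphs of each degree of any cocompact lattice (Corollary~\ref{cor:finite}).

The results were suggested by an analogy. A walk conditioned on its limit stays near a flat, and there it resembles a directed polymer with $d=r-1$ transverse dimensions. Our exponent $q$ is the number $1+2/d$, which Junk \cite{J} obtained as a lower bound for the critical moment of a polymer in weak disorder. Junk and Lacoin \cite{JL} prove that vanishing free energy implies weak disorder, and Theorem~\ref{thm:web} shows that the corresponding statement for groups is false. Both papers use an independent environment, which is not available here. Instead we cut the trajectory at the occurrences of a rare block and estimate the entropy of the pieces. This is in the spirit of the rare stretch argument of Giacomin and Toninelli \cite{GT}.

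Section~\ref{sect:geometry} collects the geometric facts that we use, and Section~\ref{sect:walks} those concerning random walks. The main theorem is stated and proved in Section~\ref{sect:main}. Section~\ref{sect:applications} contains the applications to the singularity conjecture and the two examples.

\section{Buildings and symmetric spaces}\label{sect:geometry}

Let $G$ be a finite product of groups $\mathbf G_i(k_i)$, where each $k_i$ is $\RR$ or some $\QQ_p$, and $\mathbf G_i$ is a connected semisimple $k_i$-group. We assume that the sum $r$ of the $k_i$-ranks is at least $2$. Our reference for this section is Benoist and Quint \cite[Chapters~6 and~8]{BQ}.

\subsection{Vector distance}

The group $G$ acts on a product $\Delta$ of symmetric spaces and Bruhat-Tits buildings. Fix a point $o\in\Delta$ which is a good special vertex in each building factor, and let $K$ be its stabiliser. Let $\fa\cong\RR^r$ be the model apartment and $\fa^+$ the fundamental sector. The vector distance from $o$ to $go$ is the Cartan projection $\kappa(g)\in\fa^+$. Let $2\rho$ be the sum of the positive restricted roots, with multiplicities, so that $e^{2\rho}$ is the modulus character of a minimal parabolic subgroup $P$. We write
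\[
|g|=2\rho\bigl(\kappa(g)\bigr).
\]
This is comparable to $\|\kappa(g)\|$, and $|g^{-1}|=|g|$.

For each simple root $\alpha$ there is an irreducible proximal representation $(\pi_\alpha,V_\alpha)$ whose highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$. It carries a $K$-invariant norm for which $\log\|\pi_\alpha(g)\|=\chi_\alpha(\kappa(g))$. We have $2\rho=\sum_\alpha c_\alpha\chi_\alpha$ with all $c_\alpha>0$. Hence the \textit{defect}
\[
\df(g,g')=|g|+|g'|-|gg'|
\]
satisfies $0\leq\df(g,g')\leq2\min(|g|,|g'|)$. Moreover each $\chi_\alpha\circ\kappa$ is subadditive and the $\chi_\alpha$ form a basis of $\fa^*$, so that
\begin{equation}\label{eq:vectordefect}
\|\kappa(g)+\kappa(g')-\kappa(gg')\|\leq C\df(g,g').
\end{equation}

For $a\in\fa$ the set $\{g\mid\|\kappa(g)-a\|\leq1\}$ has Haar measure at most $Ce^{2\rho(a)}$. This follows from the integration formula for the Cartan decomposition (see Macdonald \cite{M} for the $p$-adic case). Multiplying $g$ by an element of a fixed compact set changes $\kappa(g)$ by a bounded amount. So for every discrete subgroup $\Gamma$ there is a constant $C$ with
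\begin{equation}\label{eq:count}
\#\{\gamma\in\Gamma\mid\|\kappa(\gamma)-a\|\leq1\}\leq Ce^{2\rho(a)}\qquad\text{for all }a\in\fa.
\end{equation}

\subsection{Chambers at infinity}

The space $\Omega=G/P$ embeds in the product of the projective spaces of the $V_\alpha$, and we give it the induced metric $d$. Let $m$ be the $K$-invariant probability measure on $\Omega$. Then $m(B(\xi,\delta))$ is comparable to $\delta^D$ for $\delta\leq1$, where $D$ is the Hausdorff dimension of $\Omega$. The kernel $J(g,\xi)=\frac{d(gm)}{dm}(\xi)$ satisfies
\begin{equation}\label{eq:kernel}
J(gg',\xi)=J(g,\xi)J(g',g^{-1}\xi),\qquad
J(g,g\xi)=\prod_\alpha\left(\frac{\|\pi_\alpha(g)v_\alpha\|}{\|v_\alpha\|}\right)^{c_\alpha},
\end{equation}
where $v_\alpha$ spans the line of $V_\alpha$ determined by $\xi$.

\begin{defn}
For a probability measure $\nu$ on $\Omega$, let $\dim\nu$ be the infimum of the Hausdorff dimensions of the Borel sets of full measure. The \textit{density at scale $\delta$} of $\nu$ is the function $\nu_\delta(\xi)=\delta^{-D}\nu(B(\xi,\delta))$.
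\end{defn}

If $\dim\nu<D$ then $\nu$ is singular with respect to $m$.

\section{Random walks}\label{sect:walks}

\subsection{Definitions}

Let $\mu$ be a finitely supported probability measure on a discrete subgroup $\Gamma$ of $G$. Let $g_1,g_2,\ldots$ be independent with law $\mu$, so that $X_n=g_1\cdots g_n$ has law $\mu^n$. The letters $c,C$ denote positive constants which depend only on $G$, $\Gamma$ and $\mu$, and which may change from line to line.

\begin{defn}
The measure $\mu$ is \textit{non-elementary} if, for each simple root $\alpha$, the semigroup generated by $\pi_\alpha(\supp\mu)$ is strongly irreducible and contains a proximal element.
\end{defn}

For real groups this holds whenever $\supp\mu$ generates a Zariski dense subgroup \cite[Chapter~6]{BQ}. From now on $\mu$ is non-elementary. There is then a unique probability measure $\nu$ on $\Omega$ with $\mu*\nu=\nu$, the harmonic measure. With $H$ denoting Shannon entropy, put
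\[
\lambda=\lim_{n\to\infty}\frac{\EE\,\kappa(X_n)}n,\qquad
\ell=2\rho(\lambda),\qquad
h=\lim_{n\to\infty}\frac{H(X_n)}n.
\]
By subadditivity $\EE|X_n|\geq n\ell$. By Kingman's theorem and the Shannon theorem \cite{KV},
\begin{equation}\label{eq:shannon}
\tfrac1n|X_n|\to\ell\qquad\text{and}\qquad-\tfrac1n\log\mu^n(X_n)\to h\qquad\text{almost surely}.
\end{equation}

\subsection{Deviation estimates}

We use two results on products of random matrices \cite[Proposition~14.3 and Lemma~14.11]{BQ}. Let $M_n$ be a finitely supported random walk on $GL(V)$, over a local field, whose steps generate a strongly irreducible proximal semigroup. First, for any two lines $x,x'$ of $V$, the distance from $M_nx$ to $M_nx'$ exceeds $e^{-cn}$ with probability at most $Ce^{-cn}$. Second, for all non-zero $v\in V$ and $f\in V^*$,
\begin{equation}\label{eq:BQ}
\PP\bigl[\,|f(M_nv)|<e^{-t}\|f\|\,\|M_nv\|\,\bigr]\leq Ce^{-ct}\qquad\text{for }0\leq t\leq n.
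\end{equation}

\begin{lemma}\label{lem:deviation}
For all $g,g'\in G$, all $\xi,\xi'\in\Omega$ and all $0\leq t\leq n$,
\begin{enumerate}
\item[\rm(a)] $\PP\bigl[\,|gX_ng'|<|g|+|X_n|+|g'|-t\,\bigr]\leq Ce^{-ct}$,
\item[\rm(b)] $\PP\bigl[\,\log J(X_n,X_n\xi)<|X_n|-t\,\bigr]\leq Ce^{-ct}$,
\item[\rm(c)] $\PP\bigl[\,d(X_n\xi,X_n\xi')>e^{-cn}\,\bigr]\leq Ce^{-cn}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_n=\pi_\alpha(X_n)$. Part (c) is the first result quoted above. Next apply \eqref{eq:BQ} to the transposed walk, with $f$ running through a basis of $V_\alpha^*$. This gives $\|M_nv\|\geq e^{-t}\|M_n\|\,\|v\|$ outside an event of probability $Ce^{-ct}$, and (b) follows from \eqref{eq:kernel}.

For (a), choose $v_0$ and $f_0$ at which $\pi_\alpha(g')$ and the transpose of $\pi_\alpha(g)$ attain their norms. Put $v=\pi_\alpha(g')v_0$ and $f=f_0\circ\pi_\alpha(g)$. Then
\[
\|\pi_\alpha(gX_ng')\|\geq\|\pi_\alpha(g)\|\,\|\pi_\alpha(g')\|\,\frac{|f(M_nv)|}{\|f\|\,\|v\|}.
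\]
The last factor is at least $e^{-2t}\|M_n\|$ outside an event of probability $Ce^{-ct}$. Take logarithms, sum over $\alpha$ with the weights $c_\alpha$, and rescale $t$.
\end{proof}

\begin{lemma}\label{lem:moments}
For all $n\geq0$ and $g\in G$,
\[
\EE\df(X_n,g)^2\leq C,\quad
\EE\df(g,X_n)^2\leq C,\quad
\EE|X_n|\leq n\ell+C,\quad
\EE\|\kappa(X_n)-n\lambda\|^2\leq Cn.
\]
\end{lemma}

\begin{proof}
Both defects are at most $Cn$, so by Lemma~\ref{lem:deviation}(a) they have uniform exponential tails. By \eqref{eq:vectordefect}, the vector $\kappa(X_{n+k})$ therefore differs from the sum of the independent vectors $\kappa(X_n)$ and $\kappa(X_n^{-1}X_{n+k})$ by an error which is bounded in $L^2$. So $n\mapsto\EE\,\kappa(X_n)$ is additive up to a bounded error, whence $\EE\,\kappa(X_n)=n\lambda+O(1)$. Let $\sigma_j$ be the largest standard deviation of $\kappa(X_n)$ for $n\leq2^j$. The same decomposition gives $\sigma_{j+1}\leq\sqrt2\,\sigma_j+C$, and so $\sigma_j\leq C2^{j/2}$.
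\end{proof}

\section{Random walks of maximal entropy}\label{sect:main}

For $s>1$ put
\[
Z_n(s)=\sum_{\gamma\in\Gamma}\mu^n(\gamma)^s\,e^{(s-1)|\gamma|}=\EE\,w_n(X_n)^{s-1},
\qquad\text{where}\quad w_n(\gamma)=\mu^n(\gamma)e^{|\gamma|}.
\]
We can now state the rigidity theorem.

\begin{thm}\label{thm:main}
Let $\mu$ be a finitely supported non-elementary probability measure on a discrete subgroup of $G$, and let $q=(r+1)/(r-1)$. The conditions below are equivalent.
\begin{enumerate}
\item[\rm(1)] $h=2\rho(\lambda)$.
\item[\rm(2)] $\sup_nZ_n(q)<\infty$.
\item[\rm(3)] There is a constant $C$ with $\|\nu_\delta\|_{L^q(m)}\leq C\log^2(1/\delta)$ for all $0<\delta\leq1/2$.
\item[\rm(4)] $\dim\nu=D$.
\end{enumerate}
\end{thm}

We prove the implications in cyclic order. The main one is (1)\,$\Rightarrow$\,(2). It rests on a lower bound for $\ell-h$, and the exponent comes from the following lemma. Let $\Pi$ be the orthogonal projection of $\fa$ onto a hyperplane orthogonal to $\lambda$.

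\begin{lemma}\label{lem:entropy}
Let $T\geq1$, and let $A$ be a $\Gamma$-valued random variable. Then
\[
H(A)\leq\EE|A|+\frac{r+1}2\log T+\frac{\EE\|\kappa(A)\|}T+\frac{\EE\|\Pi\kappa(A)\|}{\sqrt T}+C.
\]
\end{lemma}

\begin{proof}
For any positive function $F$ on the set of values of $A$, Jensen's inequality gives
\begin{equation}\label{eq:gibbs}
H(A)\leq-\EE\log F(A)+\log\textstyle\sum_\gamma F(\gamma).
\end{equation}
Take $F(\gamma)=\exp\bigl(-|\gamma|-\|\kappa(\gamma)\|/T-\|\Pi\kappa(\gamma)\|/\sqrt T\,\bigr)$. By \eqref{eq:count},
\[
\sum_{\gamma\in\Gamma}F(\gamma)\leq C\int_{\fa}\exp\bigl(-\|a\|/T-\|\Pi a\|/\sqrt T\,\bigr)\,da\leq C\,T\cdot T^{(r-1)/2}.\qedhere
\]
\end{proof}

For a finite set $E\subseteq\Gamma$ write $M(E)=\sum_{\gamma\in E}e^{-|\gamma|}$.

\begin{prop}\label{prop:key}
There is a constant $C$ such that for all $n\geq1$ and all finite $E\subseteq\Gamma$ with $p=\mu^n(E)>0$,
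\[
\frac np\,(\ell-h)\;\geq\;\log\frac1{M(E)}-\frac{r+1}2\log\frac np-C.
\]
\end{prop}

\begin{proof}
Divide the steps of the walk into consecutive blocks of length $n$, and call a block \textit{marked} if its product lies in $E$. The blocks are marked independently, each with probability $p$. Let $\tau$ be the time at which the first marked block ends, and put
\[
T=\EE\,\tau=n/p,\qquad A=X_{\tau-n},\qquad R=A^{-1}X_\tau\in E.
\]
Let $\mathcal U_j$ be the event that the first $j$ blocks are unmarked. For a random variable $f\geq0$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:CS}
\EE[f\one_{\mathcal U_j}]\leq(1-p)^{j/2}\,(\EE f^2)^{1/2}.
\end{equation}
Note that $\sum_{j\geq0}p(1-p)^{j/2}\leq2$ and $\sum_{j\geq0}p(1-p)^{j/2}\sqrt j\leq Cp^{-1/2}$.

\smallskip\noindent\textit{Step 1: The entropy of $X_\tau$.}
Since $\mu$ has finite support, $\EE\|\kappa(A)\|\leq CT$. Since $\Pi\lambda=0$, Lemma~\ref{lem:moments} and \eqref{eq:CS} give
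\[
\EE\|\Pi\kappa(A)\|=\sum_{j\geq0}p\,\EE\bigl[\|\Pi\kappa(X_{jn})\|\one_{\mathcal U_j}\bigr]
\leq C\sum_{j\geq0}p(1-p)^{j/2}\sqrt{jn}\leq C\sqrt T.
\]
Apply Lemma~\ref{lem:entropy} to $A$, and apply \eqref{eq:gibbs} to $R$ with $F(\gamma)=e^{-|\gamma|}$. We obtain
\begin{equation}\label{eq:step1}
H(X_\tau)\leq H(A)+H(R)\leq\EE|A|+\EE|R|+\frac{r+1}2\log T+\log M(E)+C.
\end{equation}

\smallskip\noindent\textit{Step 2: We have $\EE|A|+\EE|R|\leq T\ell+C$.}
Fix $N$. On the event $\{\tau\leq N\}$ write $X_N=ARY$, so that
\begin{equation}\label{eq:split}
|X_N|=|A|+|R|+|Y|-\df(R,Y)-\df(A,RY).
\end{equation}
Given the walk up to time $\tau$, the element $Y$ has law $\mu^{N-\tau}$. So the conditional mean of $|Y|$ is at least $(N-\tau)\ell$, and that of $\df(R,Y)$ is at most $C$, by Lemma~\ref{lem:moments}.

To bound the other defect, note that $\tau=(j+1)n$ if and only if $\mathcal U_j$ occurs and block $j+1$ is marked. In that case $A=X_{jn}$ and $RY=X_{jn}^{-1}X_N$. The element $X_{jn}^{-1}X_N$ and the marking of block $j+1$ depend only on the steps after time $jn$. Conditioning on those steps and using \eqref{eq:CS}, we get
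\[
\EE\bigl[\df(A,RY)\one_{\tau\leq N}\bigr]
\leq\sum_{j\geq0}p\,\sup_{g\in G}\EE\bigl[\df(X_{jn},g)\one_{\mathcal U_j}\bigr]
\leq C\sum_{j\geq0}p(1-p)^{j/2}\leq C.
\]
Now integrate \eqref{eq:split} over $\{\tau\leq N\}$. Since $|X_N|\geq0$ and $\EE|X_N|\leq N\ell+C$, we find that
\[
\EE\bigl[(|A|+|R|)\one_{\tau\leq N}\bigr]\leq\ell\,\EE\min(\tau,N)+C.
\]
It remains to let $N\to\infty$.

\smallskip\noindent\textit{Step 3: We have $Th\leq H(X_\tau)$.}
This follows from Forghani's formula for the entropy of a stopped walk \cite{F}, and we include the short argument. Let $\tau_k$ be the end of the $k$th marked block, and let $\eps>0$. The element $X_{\tau_k}$ is a product of $k$ independent copies of $X_\tau$. So with probability tending to $1$ it lies in a set $S_k$ with at most $e^{k(H(X_\tau)+\eps)}$ elements. Also $\tau_k/k\to T$ almost surely. By \eqref{eq:shannon}, with probability tending to $1$ there is therefore an $N\leq2kT$ with
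\[
X_N\in S_k\qquad\text{and}\qquad\mu^N(X_N)\leq e^{-k(Th-\eps)}.
\]
This event has probability at most $2kT\,e^{k(H(X_\tau)-Th+2\eps)}$. Hence $Th\leq H(X_\tau)+2\eps$.

\smallskip
Inserting Steps 2 and 3 in \eqref{eq:step1} proves the proposition.
\end{proof}

For $E=\supp\mu^n$ we have $p=1$, and $M(E)\leq Cn^r$ by \eqref{eq:count}. Letting $n\to\infty$ recovers the inequality $h\leq\ell$.

\begin{proof}[Proof of Theorem~\ref{thm:main}, {\rm(1)}\,$\Rightarrow$\,{\rm(2)}]
Note that $2/(r+1)=1-1/q$. So if $h=\ell$ then Proposition~\ref{prop:key} becomes
\[
\mu^n(E)\leq Cn\,M(E)^{1-1/q}.
\]
For $E=\{\gamma\mid w_n(\gamma)\geq u\}$ we have $M(E)\leq\mu^n(E)/u$. It follows that
\[
\PP[w_n(X_n)\geq u]\leq Cn^q\,u^{-(q-1)}.
\]
Since $w_n\leq e^{Cn}$, summing over $u=1,e,e^2,\ldots$ gives
\begin{equation}\label{eq:poly}
Z_n(q)\leq Cn^{q+1}.
\end{equation}

We now remove the polynomial factor. By Lemma~\ref{lem:deviation}(a) there is an integer $n_0$ such that for all $g,g'\in\Gamma$ some $f=f(g,g')$ in $\supp\mu^{n_0}$ satisfies $|gfg'|\geq|g|+|g'|-n_0$. The $q$th power of a sum of nonnegative terms is at least the sum of their $q$th powers, and so
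\[
Z_{n+n_0+k}(q)\geq\sum_{g,g'}\bigl(\mu^n(g)\,\mu^{n_0}(f)\,\mu^k(g')\bigr)^qe^{(q-1)|gfg'|}\geq c\,Z_n(q)Z_k(q).
\]
If $cZ_n(q)>1$ for some $n$, then $Z_{j(n+n_0)}(q)\geq(cZ_n(q))^j$ grows exponentially in $j$. This contradicts \eqref{eq:poly}. Thus $Z_n(q)\leq1/c$ for all $n$.
\end{proof}

The next implication transfers this estimate to the boundary.

\begin{lemma}\label{lem:overlap}
For all $\xi\in\Omega$ and $L\geq1$ we have $\sum_{\gamma\in\Gamma,\,|\gamma|\leq L}e^{-|\gamma|}J(\gamma,\xi)\leq CL^r$.
\end{lemma}

\begin{proof}
By \eqref{eq:kernel}, the function $g\mapsto e^{-|g|}J(g,\xi)$ changes by a bounded factor when $g$ is multiplied on the right by an element of a fixed compact set. As $\Gamma$ is discrete, the sum is at most
\[
C\int_{|g|\leq L+C}e^{-|g|}J(g,\xi)\,dg.
\]
This integral does not depend on $\xi$, because $J(kg,k\xi)=J(g,\xi)$ for $k\in K$, and $K$ is transitive on $\Omega$. Averaging over $\xi$ shows that it equals $\int_{|g|\leq L+C}e^{-|g|}\,dg\leq CL^r$.
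\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, {\rm(2)}\,$\Rightarrow$\,{\rm(3)}]
The density of $\mu^n*m$ is $\phi_n=\sum_\gamma e^{-|\gamma|}J(\gamma,\cdot)\,w_n(\gamma)$. By H\"older's inequality and Lemma~\ref{lem:overlap},
\[
\phi_n^q\leq(Cn^r)^{q-1}\sum_\gamma e^{-|\gamma|}J(\gamma,\cdot)\,w_n(\gamma)^q.
\]
The last sum has integral $Z_n(q)$. Hence $\|\phi_n\|_q\leq Cn^{2r/(r+1)}\leq Cn^2$.

Let $\xi$ and $\xi'$ be independent of the walk, with laws $\nu$ and $m$. Then $X_n\xi$ has law $\nu$ and $X_n\xi'$ has density $\phi_n$. Take $n=\lceil C\log(1/\delta)\rceil$ with $C$ large. Lemma~\ref{lem:deviation}(c) gives
\[
\nu\bigl(B(\zeta,\delta)\bigr)\leq\int_{B(\zeta,2\delta)}\phi_n\,dm+\delta^D\qquad\text{for all }\zeta\in\Omega.
\]
Averaging over balls of radius $2\delta$ is bounded on $L^q(m)$, uniformly in $\delta$. So $\|\nu_\delta\|_q\leq Cn^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, {\rm(3)}\,$\Rightarrow$\,{\rm(4)}]
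Let $F^\delta$ be the $\delta$-neighbourhood of a Borel set $F\subseteq\Omega$. By Fubini's theorem and H\"older's inequality,
\begin{equation}\label{eq:sets}
\nu(F)\leq C\int_{F^\delta}\nu_\delta\,dm\leq C\log^2(1/\delta)\;m(F^\delta)^{2/(r+1)}.
\end{equation}
Suppose that $F$ has Hausdorff dimension less than $s$, where $s<D$. For every $j_0$ we can cover $F$ by sets $F_j$ with $j\geq j_0$, where $F_j$ is a union of at most $2^{js}$ balls of radius $2^{-j}$. By \eqref{eq:sets},
\[
\nu(F)\leq C\sum_{j\geq j_0}j^2\,2^{-2j(D-s)/(r+1)}.
\]
Letting $j_0\to\infty$ gives $\nu(F)=0$.
\end{proof}

The last implication is a standard covering argument (compare \cite{L,KL}).

\begin{proof}[Proof of Theorem~\ref{thm:main}, {\rm(4)}\,$\Rightarrow$\,{\rm(1)}]
Suppose that $\ell-h=3\eps>0$. Put
\[
S_n=\{\gamma\mid\mu^n(\gamma)\geq e^{-n(h+\eps)}\},\qquad
F_n=\bigcup_{\gamma\in S_n}\{\xi\mid J(\gamma,\xi)\geq e^{n(\ell-\eps)}\}.
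\]
Since $\nu=\mu^n*\nu$, it follows from \eqref{eq:shannon} and Lemma~\ref{lem:deviation}(b) that $\nu(F_n)\to1$. Thus $\limsup F_n$ has full measure.

By \eqref{eq:kernel} there is a constant $L$ such that $\log J(\gamma,\cdot)$ is $e^{Ln}$-Lipschitz for all $\gamma\in\supp\mu^n$. Let $\delta_n=e^{-Ln}$. Each $J(\gamma,\cdot)$ has integral $1$, and $\#S_n\leq e^{n(h+\eps)}$. So the $\delta_n$-neighbourhood of $F_n$ has $m$-measure at most $e^{1-\eps n}$. Hence $F_n$ is covered by $C\delta_n^{-D+\eps/L}$ balls of radius $2\delta_n$, and $\dim\nu\leq D-\eps/L$.
\end{proof}

\begin{remark}\label{rem:jensen}
If $\sup_nZ_n(s)<\infty$ for some $s>1$, then $\EE|X_n|-H(X_n)=\EE\log w_n(X_n)$ is bounded above, by Jensen's inequality. So $h=\ell$, and all the conditions of the theorem hold.
\end{remark}

\section{Applications and examples}\label{sect:applications}

\subsection{The singularity conjecture}

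Write $|\gamma|_\infty=\lim_k|\gamma^k|/k$.

\begin{cor}\label{cor:criteria}
Let $\mu$ be as in Theorem~\ref{thm:main}. Each of the following conditions implies that $\dim\nu<D$, and hence that $\nu$ is singular.
\begin{enumerate}
\item[\rm(a)] There are $\gamma\in\Gamma$ and $n\geq1$ with $\mu^n(\gamma)>\exp\bigl(-\frac2{r+1}|\gamma|_\infty\bigr)$.
\item[\rm(b)] There is a point $\xi\in\Omega$ with $\displaystyle\liminf_{\delta\to0}\frac{\log\nu(B(\xi,\delta))}{\log\delta}<\frac{2D}{r+1}$.
\end{enumerate}
\end{cor}

\begin{proof}
In case (a), $Z_{nk}(q)\geq\mu^n(\gamma)^{kq}e^{(q-1)k|\gamma|_\infty}$ is unbounded in $k$. In case (b), the inequality \eqref{eq:sets} fails for some balls $F=B(\xi,\delta)$ with $\delta$ small.
\end{proof}

For $G=SL_d(\RR)$ the threshold in (a) is $\prod_{i<j}|z_j/z_i|^{2/d}$, where $z_1,\ldots,z_d$ are the eigenvalues of $\gamma$ in order of decreasing modulus. The threshold in (b) is $d-1$.

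\begin{cor}\label{cor:finite}
Let $G$ be real without compact factors, let $\Gamma$ be a cocompact lattice in $G$, and let $N\geq1$. There is a finite set $F_N\subseteq\Gamma$ with the following property. If $\mu$ is non-elementary, all of its atoms have mass at least $1/N$, and $\dim\nu=D$, then $\supp\mu$ lies in a $\Gamma$-conjugate of $F_N$.

In particular, for all but finitely many conjugacy classes of $N$-element generating sets of $\Gamma$, the simple random walk has singular harmonic measure.
\end{cor}

\begin{proof}
Let $S=\supp\mu$ and $\Lambda=N^{(r+1)/2}$. For $\gamma\in S^n$ we have $\mu^n(\gamma)\geq N^{-n}$, and so condition (2) gives $e^{|\gamma|}\leq C\Lambda^n$. Every positive root is at most $2\rho$ on $\fa^+$, and thus $\|\Ad\gamma\|\leq C\Lambda^n$. Therefore
\[
\|v\|'=\sup_{n\geq0}\,\max_{\gamma\in S^n}\,\Lambda^{-n}\|(\Ad\gamma)v\|
\]
is a norm on the Lie algebra $\mathfrak g$, and $\|\Ad g\|'\leq\Lambda$ for $g\in S$. By John's theorem there is a Euclidean norm for which these operator norms are at most $\Lambda\sqrt{\dim\mathfrak g}$. So some point of the symmetric space of $SL(\mathfrak g)$ is moved by the elements of $S$ a distance which is bounded in terms of $N$ and $G$ alone.

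After rescaling its factors, $\Delta$ is a closed convex $G$-invariant subset of this symmetric space. The nearest point projection onto $\Delta$ is equivariant and does not increase distances, so we may take the point in $\Delta$. After conjugating $S$ in $\Gamma$, the point lies in a fixed compact set. The first statement follows because $\Gamma$ acts properly on $\Delta$. For the second, $\Gamma$ is Zariski dense by Borel's density theorem, so the uniform measure on a generating set is non-elementary.
\end{proof}

\subsection{The exponent is optimal}

Both examples lie in $G=PGL_2(\QQ_2)^r$, so that $\Delta$ is a product of $r$ trees of degree $3$ and $D=r$. In $PGL_2(\QQ_2)$ let
\[
a=\begin{pmatrix}0&1\\2&0\end{pmatrix},\qquad
b=\begin{pmatrix}0&-1\\1&1\end{pmatrix},\qquad u_0=ba,\qquad u_1=b^2a.
\]
The involution $a$ exchanges the standard vertex $o$ with a neighbour. The element $b$ has order $3$, fixes $o$, and permutes its neighbours cyclically. So reduced words in $a,b,b^2$ trace paths without backtracking, and $\Gamma_0=\langle a,b\rangle=\langle u_0,u_1\rangle$ is a cocompact lattice isomorphic to $\ZZ/2*\ZZ/3$. We take $\Gamma=\Gamma_0^r$.

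Products of $u_0$ and $u_1$ correspond bijectively to the geodesics from $o$ which avoid $ao$, and we write them as words in the letters $0,1$. A word $g$ of length $n$ has $e^{|g|}=2^n$. The infinite words form an open and closed subset of the boundary of the tree, on which $m$ is a multiple of the uniform Bernoulli measure.

Our measures $\mu$ will be carried by $r$-tuples of words, and their projection to each factor will charge both letters. Since $\Gamma_0$ is Zariski dense and $u_0$ is hyperbolic, such a measure is non-elementary. Its harmonic measure is the law of the infinite concatenation $g_1g_2\cdots$.

\begin{thm}\label{thm:sharp}
Let $r\geq4$ and $q'>q=(r+1)/(r-1)$. There is a non-elementary measure $\mu$, whose support is finite and generates $\Gamma$ as a group, such that $h=2\rho(\lambda)$, while $Z_k(q')$ and $\|\nu_{2^{-k}}\|_{q'}$ grow exponentially in $k$.
\end{thm}

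\begin{proof}
As $q<2$, we can choose $s$ with $q<s<\min(2,q')$. Choose $\beta$ with $1-1/s<\beta<1-1/q'$. Let $n$ be large, $Q=2^n$ and $\eps=Q^{-\beta}\leq1/2$. Let $E$ be the set of $r$-tuples of words of length $n$ whose sum in $(\ZZ/2)^n$ is zero, so that $\#E=Q^{r-1}$. Let $\mu$ give mass $\eps Q^{1-r}$ to each element of $E$, and mass $(1-\eps)/(2r)$ to each of the $2r$ tuples of total length $1$.

We have
\[
\sum_{g\in E}\mu(g)^{q'}e^{(q'-1)|g|}=\eps^{q'}Q^{q'-1}>1.
\]
Distinct sequences of $k$ elements of $E$ have distinct products, and these products define disjoint balls of radius $2^{-nk}$ in $\Omega$. So $Z_k(q')$ and $\|\nu_{2^{-nk}}\|_{q'}^{q'}$ are at least $c\,(\eps^{q'}Q^{q'-1})^k$. By Remark~\ref{rem:jensen}, it remains to show that $Z_k(s)$ is bounded.

Let $\xi=(\xi_1,\ldots,\xi_r)$ consist of independent uniform infinite words. For $x\in\NN^r$ let $\xi|x$ be the tuple of prefixes of lengths $x_1,\ldots,x_r$, and put
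\[
W(x)=2^{\|x\|_1}\sum_{k\geq0}\mu^k(\xi|x),
\]
with $W=0$ outside $\NN^r$. Then $Z_k(s)\leq\sum_x\EE\,W(x)^s$ for every $k$. Let $v=(n,\ldots,n)$. Let $\eta(y)=Q-1$ if the $n$ letters of each $\xi_i$ which follow position $y_i$ together form an element of $E$, and let $\eta(y)=-1$ otherwise. Decomposing according to the last step gives
\[
W(x)=\one_{x=0}+\frac{1-\eps}r\sum_{i=1}^rW(x-e_i)+\eps\,W(x-v)\bigl(1+\eta(x-v)\bigr).
\]
Let $U$ be the Green function of the walk on $\ZZ^r$ which makes each short step $e_i$ with probability $(1-\eps)/r$, and the long step $v$ with probability $\eps$. The recursion is equivalent to
\begin{equation}\label{eq:duhamel}
W(x)=U(x)+\eps\sum_yW(y)\,\eta(y)\,U(x-y-v).
\end{equation}

\smallskip\noindent\textit{Claim:} $\sum_xU(x)^s\leq C_0$, where $C_0$ depends only on $r$ and $s$.

\smallskip
Let us first finish the proof using the claim. The variable $W(y)\eta(y)$ depends only on $\xi|(y+v)$. For each $i$ it has conditional mean zero, given the first $y_i$ letters of $\xi_i$ and all the other words. Restrict the sum in \eqref{eq:duhamel} to one coset of $n\ZZ^r$. If we group the terms of any part of this sum according to the value of $y_i$, then we obtain martingale differences. For $1\leq s\leq2$, martingale differences satisfy the inequality $\EE|\sum d_j|^s\leq2\sum\EE|d_j|^s$ of von Bahr and Esseen \cite{vBE}. We apply it once for each coordinate. There are $n^r$ cosets, $\eta(y)$ is independent of $W(y)$, and $\EE|\eta(y)|^s\leq2Q^{s-1}$. Therefore
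\[
\EE\,W(x)^s\leq2U(x)^s+4(2n)^r\eps^sQ^{s-1}\sum_y\EE\,W(y)^s\;U(x-y-v)^s.
\]
The finite sums $\Sigma_N=\sum_{\|x\|_1\leq N}\EE\,W(x)^s$ thus satisfy
\[
\Sigma_N\leq2C_0+4C_0(2n)^rQ^{s-1-\beta s}\,\Sigma_N.
\]
Since $\beta s>s-1$, the coefficient of $\Sigma_N$ on the right is at most $1/2$ for large $n$. Then $\Sigma_N\leq4C_0$ for all $N$, as required.

\smallskip\noindent\textit{Proof of the claim.}
Let $b_t$ be the law of a sum of $t$ independent uniform short steps. It is multinomial, so $\max b_t\leq C_r(1+t)^{-(r-1)/2}$. Let $\theta_{j,t}$ be the probability that the walk visits the level $\|x\|_1=j$ having made exactly $t$ short steps. The pair $(j,t)$ determines the number of long steps. So on level $j$ the function $U$ is a combination of translates of the $b_t$, with weights $\theta_{j,t}$. We have $\sum_t\theta_{j,t}\leq1$ and $\sum_j\theta_{j,t}=1/(1-\eps)\leq2$. By convexity,
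\[
\sum_xU(x)^s\leq2\sum_{t\geq0}\|b_t\|_s^s\leq2C_r^{s-1}\sum_{t\geq0}(1+t)^{-(r-1)(s-1)/2}.
\]
The series converges because $s>q$.
\end{proof}

\subsection{A singular harmonic measure of full dimension}

Let $\check\mu(g)=\mu(g^{-1})$ be the reflected measure, and let $\check\nu$ be its harmonic measure.

\begin{thm}\label{thm:web}
For each $r\geq2$ there is a non-elementary measure $\mu$, whose support is finite and generates a cocompact lattice of $PGL_2(\QQ_2)^r$ as a group, such that $h=2\rho(\lambda)$ and $\nu$ is singular. Moreover $\check\nu$ has a bounded density.
\end{thm}

\begin{proof}
It is enough to treat $r=2$, since in each further factor we may use an independent uniform letter. Write $\bar x=1-x$, and let $\mu$ be uniform on the set $S$ of the eight pairs of words
\[
(zx,\;x)\qquad\text{and}\qquad(x,\;z\bar x),\qquad x,z\in\{0,1\}.
\]
The group generated by $S$ projects onto each factor $\Gamma_0$. It contains $(b,1)$ and $(1,b)$, because $u_1u_0^{-1}=b$. The normal closure of $b$ has index $2$ in $\Gamma_0$, so this group has finite index in $\Gamma$.

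A product of elements of $S$ determines its last factor, as one sees by comparing the last letters of the two words. Hence $\mu^n(\gamma)=8^{-n}=e^{-|\gamma|}$ on $S^n$, and $h=\ell=\log8$.

We have $u_x^{-1}=au_{\bar x}a$. So $\check\mu$ is conjugate to the uniform measure on the pairs $(xz,x)$ and $(x,\bar xz)$. Every pair of infinite words begins with exactly one of these eight pairs. Thus the uniform Bernoulli measure is stationary for them, and $\check\nu$ is a translate of it.

It remains to show that the set of infinite products of elements of $S$, which carries $\nu$, has Bernoulli measure zero. Let $\xi_1(i)$ and $\xi_2(j)$, for $i,j\in\ZZ$, be independent uniform letters. Define a random map $\Phi:\ZZ^2\to\ZZ^2$ by
\[
\Phi(i,j)=\begin{cases}(i-2,\,j-1)&\text{if }\xi_1(i)=\xi_2(j),\\(i-1,\,j-2)&\text{if }\xi_1(i)\neq\xi_2(j).\end{cases}
\]
Let $I$ be the set of points which have an infinite chain of preimages, so that $\Phi(I)=I$. A point $(i,j)$ lies in $I$ exactly when the pair of words
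\[
\bigl(\xi_1(i+1)\xi_1(i+2)\cdots,\;\;\xi_2(j+1)\xi_2(j+2)\cdots\bigr)
\]
is an infinite product of elements of $S$. So we must show that $\PP[0\in I]=0$.

By translation invariance (the mass transport principle),
\[
\EE\,\#\{y\in I\mid\Phi(y)=0\}=\sum_{y\in\ZZ^2}\PP[0\in I,\;\Phi(0)=-y]=\PP[0\in I].
\]
The cardinality on the left is at least $1$ when $0\in I$. So it is almost surely at most $1$, and $\Phi$ is almost surely injective on $I$.

Suppose that $\PP[0\in I]>0$. By Poincar\'e recurrence there is a $k\geq1$ for which the event $\mathcal A=\{0\in I,\;(k,-k)\in I\}$ has positive probability. This event depends only on the letters $\xi_1(i)$ with $i>0$ and $\xi_2(j)$ with $j>-k$. For $t=0,\ldots,k-1$ in turn, consider the conditions
\[
\xi_1(-t)\neq\xi_2(-2t)\qquad\text{and}\qquad\xi_2(-k-t)=\xi_1(k-2t).
\]
We have $-2t>-k-t$ and $k-2t>-t$. So at each stage the two letters on the left are independent of $\mathcal A$, of the earlier conditions, and of the two letters on the right. Given $\mathcal A$, all the conditions therefore hold with probability $4^{-k}$. When they hold,
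\[
\Phi^t(0,0)=(-t,-2t)\qquad\text{and}\qquad\Phi^t(k,-k)=(k-2t,-k-t)\qquad\text{for }0\leq t\leq k.
\]
These two points coincide for $t=k$, which contradicts the injectivity of $\Phi$ on $I$.
\end{proof}

\begin{remark}
Both examples are non-symmetric walks on products of trees. We do not know whether $h=2\rho(\lambda)$ implies absolute continuity in every rank if $\mu$ is symmetric, or if $G$ is real. We have also not determined the optimal exponent in ranks $2$ and $3$.
\end{remark}

\end{document}
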